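\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\cW{\mathcal W}
\def\e{\varepsilon}
\def\l{\lambda}
\def\f{\varphi}
\def\Re{\mathop{\rm Re}}
\def\step#1{\medskip\noindent\textbf{#1}\par\nobreak\smallskip}
\def\pf#1{\noindent{\it Proof of #1}\,: }
\def\qed{\hfill$\square$\medskip}

\begin{document}

\title{\bf Finite-time stabilization for a Korteweg-de Vries equation with a Neumann boundary control at critical lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
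We study the Korteweg-de Vries equation on a bounded interval, controlled through the Neumann condition at the right endpoint, for the critical lengths at which its linearization cannot be stabilized. For every length which is not a multiple of $2\pi$, we construct a continuous time-periodic feedback law under which all small solutions vanish after a fixed time. In particular, this solves the rapid stabilization problem at these lengths. For the multiples of $2\pi$, the same result holds on an invariant hypersurface, outside of which no control produces exponential decay. We also obtain exponential stabilization by a stationary feedback law. The main proof combines a Fredholm transform on the controllable subspace with a family of return trajectories.
\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification}. 93D15, 93D40, 35Q53.

\smallskip
\noindent{\bf Key Words}. Korteweg-de Vries equation, critical lengths, finite-time stabilization, Fredholm transform.

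\section{Introduction}

Fix $L>0$. We are interested in the Korteweg-de Vries (KdV) control system
\begin{equation}\label{kdv}
\left\{
\begin{array}{l}
y_t+y_x+y_{xxx}+yy_x=0,\qquad x\in(0,L),\\[2pt]
y(t,0)=y(t,L)=0,\qquad y_x(t,L)=u(t),
\end{array}\right.
\end{equation}
with state $y(t)\in L^2=L^2(0,L)$ and control $u(t)\in\R$. The norm of $L^2$ is denoted by $|\cdot|$. Solutions are taken in the energy class $C^0_tL^2\cap L^2_tH^1_0$ on compact time intervals.

Rosier \cite{R} proved that the linearization of \eqref{kdv} at $0$ is controllable if and only if $L$ does not belong to the set of critical lengths
$$
\cN=\Big\{2\pi\sqrt{(k^2+kl+l^2)/3};\ k,l\in\Z^+\Big\},\qquad \Z^+=\{1,2,\dots\}.
$$
For $L\in\cN$, the linearized system has a finite-dimensional component of constant norm, which the control does not reach. Its decay has to be extracted from the term $yy_x$. This raises the following question.

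\medskip
Problem {\bf (R)}: Let $L\in\cN$. Is there, for each $\l>0$, a feedback law $u(t)=F(t,y(t))$ for which all small solutions of \eqref{kdv} are $O(e^{-\l t})$? Is there one for which they vanish after a finite time?
\medskip

For $L\notin\cN$, Coron and L\"u \cite{CL} obtained local rapid stabilization by mapping the linearized system onto a damped one with a Fredholm transform. For the same lengths, Nguyen \cite{N} obtained finite-time stabilization, by feedback laws which are dynamic or are defined along trajectories.

For $L\in\cN$, three kinds of results are available. The first concerns $u=0$. The origin may then be asymptotically stable, but the decay is slow \cite{CCS}.

The second concerns open-loop controls. For $L\in\cN\setminus2\pi\Z^+$, the power series method introduced in \cite{CC} gives local controllability in large time \cite{Ce,CeC}, while local null controllability fails in small time \cite{CKN,NX,ZL}.

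The third is the theorem of Coron, Rivas and Xiang \cite{CRX}, which is the closest to our work. For a class of critical lengths that excludes the multiples of $2\pi$, they built time-periodic feedback laws giving exponential decay. The rate cannot be prescribed. Rapid stabilization at critical lengths is described as completely open in \cite[Section 1.2]{N}, even for time-varying laws. (The control in \cite{N} is $y_x(t,L)-y_x(t,0)$, which gives the same trajectories.)

The multiples of $2\pi$ are special. Let $L=2\pi n$. Denote by $\frac14+\nu(y)$ the $n$-th Dirichlet eigenvalue of $-\partial_x^2-y/6$, so that $\nu(0)=0$, and by $\psi_y$ a normalized eigenfunction. Zhuo and Liu \cite[Lemma 3.1]{ZL} recently showed that every solution of \eqref{kdv} satisfies
\begin{equation}\label{lax}
\frac{d}{dt}\nu(y)=\frac23\,\nu(y)\int_0^Ly\,(\psi_y^2)_x\,dx .
\end{equation}
A proof is recalled in the appendix. As they point out, \eqref{lax} contradicts the controllability asserted for these lengths in \cite{CC,CeC}. No nonlinear controllability result is used below. We set
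$$
\cW=L^2\ \text{ if }L\notin2\pi\Z^+,\qquad
\cW=\{y\in L^2;\ \nu(y)=0\}\ \text{ if }L\in2\pi\Z^+ .
$$
By \eqref{lax}, $\cW$ and its complement are invariant, whatever the control. Our main result is the following.

\begin{theorem}\label{th1}
Let $L>0$. There exist $T,r,C>0$ and a continuous map $F:\R\times L^2\to\R$, $T$-periodic in time and satisfying $|F(t,y)|\le C(|y|+|y|^{1/2})$, with the following property. For every $s\in\R$ and every $y^0\in\cW$ with $|y^0|\le r$, system \eqref{kdv} with $u(t)=F(t,y(t))$ and $y(s)=y^0$ has a unique solution on $[s,+\infty)$, and
\begin{equation}\label{main}
|y(t)|\le C|y^0|^{1/2}\ \text{ for }t\ge s,\qquad y(t)=0\ \text{ for }t\ge s+2T .
\end{equation}
\end{theorem}

Thus one feedback law gives $|y(t)|\le C_\l e^{-\l(t-s)}|y^0|^{1/2}$ for all $\l>0$. For $L\in\cN\setminus2\pi\Z^+$, the exponent $1/2$ is optimal (Remark \ref{rem}), and $T$ cannot be small by the obstructions quoted above. The restriction to $\cW$ cannot be removed, as the following simple consequence of \eqref{lax} shows.

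\begin{proposition}\label{neg}
Let $L\in2\pi\Z^+$. There is $c>0$ such that, whatever the control, every solution of \eqref{kdv} on $[0,+\infty)$ with $y(0)\notin\cW$ satisfies $\limsup_{t\to+\infty}t|y(t)|\ge c$.
\end{proposition}

Hence both questions in Problem {\bf (R)} have a positive answer if $L\notin2\pi\Z^+$, and a negative one otherwise. Our second theorem shows that the dependence on time in \cite{CRX} is not needed for exponential decay.

\begin{theorem}\label{th2}
Let $L>0$. There exist $\mu,r,C>0$ and a continuous map $G:L^2\to\R$, locally Lipschitz on $L^2\setminus\{0\}$ and vanishing at $0$, with the following property. For every $y^0\in\cW$ with $|y^0|\le r$, system \eqref{kdv} with $u(t)=G(y(t))$ and $y(0)=y^0$ has a unique solution on $[0,+\infty)$, and $|y(t)|\le Ce^{-\mu t}|y^0|^{1/2}$.
\end{theorem}

We do not know whether $\mu$ can be prescribed in Theorem \ref{th2}, and we do not determine the smallest possible $T$ in Theorem \ref{th1}.

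Let us describe the proof of Theorem \ref{th1}. Write $y=v+z$, where $v$ lies in the controllable subspace $H$ of the linearized system and $z$ in its orthogonal complement $M$. Following the idea of \cite{CL}, we construct a transform of $H$ which adds a damping $\l$ to the linear equation. Formally, its kernel solves the kernel equation of \cite{CL}, with the Dirac mass replaced by the kernel of the projection onto $H$. We obtain it as a translation in a space of entire functions, and this bounds its norm and that of its inverse by $Ce^{L\l^{1/3}}$. (Quantitative Fredholm transforms are studied in other settings in \cite{GHMXZ}.) A period of $F$ then consists of three stages.
\begin{enumerate}
\item As in \cite{CN,X}, we use larger and larger $\l$ on shorter and shorter intervals. The states of a certain manifold $z=h(v)$ are sent to $0$. All the others are sent into the region $|v|\le C|z|^{3/4}$.
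\item From this region, the feedback launches a trajectory of size $|z|^{1/2}$ along which $z$ can be controlled, as in the return method \cite{Co1}. It uses this trajectory to land exactly on the manifold $z=h(v)$.
\item The first stage is repeated, and now ends at $0$.
\end{enumerate}
Realizing a family of open-loop trajectories by a time-varying feedback is an idea used in finite dimension in \cite{Co2}. Here it rests on a Lipschitz estimate of the control in terms of the current state.

The paper has the following plan.
\begin{itemize}
\item Section \ref{s2} constructs the transform.
\item Sections \ref{s3} and \ref{s4} treat the first and the second stage.
\item Section \ref{s5} contains the proofs of Theorem \ref{th1} and Proposition \ref{neg}.
\item Section \ref{s6} contains the proof of Theorem \ref{th2}.
\end{itemize}

\section{Construction of the transform}\label{s2}

We first fix the setting. We write $(f,g)=\int_0^Lfg\,dx$, without conjugation, and we complexify the spaces when complex functions appear. Let
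$$
Af=-f'''-f',\qquad D(A)=\{f\in H^3;\ f(0)=f(L)=f'(L)=0\}.
$$
The reflection $x\mapsto L-x$ conjugates $A$ to its adjoint $A^*$. By \cite{R}, $A$ generates a contraction semigroup $S(t)$, and
\begin{equation}\label{kato}
\int_0^1|S(t)f|_{H^1}^2dt\le C|f|^2 .
\end{equation}
Let $X=\{\psi\in C^1([0,L]);\ \psi(0)=\psi(L)=\psi'(0)=0\}$. We define elements of $X'$ by
$$
B(\psi)=\psi'(L),\qquad N(f,g)(\psi)=\frac12\int_0^Lfg\psi'dx,\qquad N(f)=N(f,f).
$$
Note that $|N(f,g)|_{X'}\le C|f||g|$. Evolution equations are understood in the sense of Duhamel's formula or, equivalently, by testing against $D(A^*)$. The next lemma is proved in the appendix.

\begin{lemma}\label{smooth}
{\rm (i)} For $t>0$, $S(t)$ maps $L^2$ into $D(A)$. It extends to an element of $\cL(X',L^2)$ which is continuous in $t>0$ and has norm at most $C(1+t^{-3/4})$.

{\rm (ii)} Let $\Lambda\in C^0([t_0,t_1];\cL(L^2,X'))$ and $f\in L^\infty(t_0,t_1;X')$. The Cauchy problem for $\dot Y=AY+\Lambda(t)Y+f$ has a unique solution in $C^0([t_0,t_1];L^2)$, given by
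$$
Y(t)=\cE(t,t_0)Y(t_0)+\int_{t_0}^t\cE(t,s)f(s)ds .
$$
Here $\cE(t,s)$ is bounded in $\cL(L^2)$, and $(t-s)^{3/4}\cE(t,s)$ is bounded and continuous for $s<t$ in $\cL(X',L^2)$. Both depend continuously on $\Lambda$, uniformly in $(t,s)$.
\end{lemma}

For $y(s)\in L^2$ and $u\in L^2_{loc}$, system \eqref{kdv} has a unique solution (see \cite{R,CRX}), and
\begin{equation}\label{energy}
|y(t)|^2\le|y(s)|^2+\int_s^tu^2 .
\end{equation}
If $u$ is bounded, this solution is the unique continuous solution of $\dot y=Ay+uB+N(y)$, by Lemma \ref{smooth}.

Let $M$ be spanned by the real and imaginary parts of the solutions of
\begin{equation}\label{phi}
\f'''+\f'+ip\f=0,\qquad \f=\f'=0\text{ at }0\text{ and }L,\qquad p\in\R .
\end{equation}
By \cite[Lemma 3.5]{R}, $M\ne\{0\}$ if and only if $L\in\cN$, and $M$ has finite dimension since $A$ has compact resolvent. A nonzero solution of \eqref{phi} satisfies $\f''(0)\f''(L)\neq0$, so it is determined by $p$ up to a factor. The value $p=0$ occurs exactly when $L\in2\pi\Z^+$, with $\f=1-\cos x$.

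Let $p_1<\dots<p_q$ be the positive values of $p$ which occur, and let $\f_j$ be corresponding solutions with $|\f_j|^2=2$. We write $M=M_0\oplus M_1$, where $M_0$ corresponds to $p=0$, and $H=M^\perp$. The orthogonal projections are $P_0,P_1,P_M,P_H$. They extend to $X'$, they commute with $S(t)$, and $P_MB=0$. We identify $M_1$ isometrically with $\C^q$ through $z_j=(z,\f_j)$. On $M$, $S(t)$ is a group of isometries, and $(S(t)z)_j=e^{-ip_jt}z_j$.

On $H$, $S(t)$ is exponentially stable. Indeed, it is compact for $t>0$, and the identity $2(Af,f)=-f'(0)^2$ shows that the eigenfunctions of $A$ with eigenvalue in $\Re s\ge0$ belong to $M$.

With $v=P_Hy$ and $z=P_My$, system \eqref{kdv} reads
\begin{equation}\label{vz}
\dot v=Av+uB+P_HN(y),\qquad \dot z=Az+P_MN(y).
\end{equation}
We shall measure states by $\rho(y)=(|v|^2+|z|)^{1/2}$.

If $L\in2\pi\Z^+$, then $\nu$ is smooth and $D\nu(0)y=-(y,1-\cos x)/(6L)$. Near $0$, $\cW$ is therefore a graph over $H\oplus M_1$, tangent to this space. Hence, for every $L$ and all small $y,\tilde y\in\cW$,
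\begin{equation}\label{graph}
|P_0y|\le C|y-P_0y|^2,\qquad y-P_0y=\tilde y-P_0\tilde y\ \Longrightarrow\ y=\tilde y .
\end{equation}

The aim of this section is the following result.

\begin{proposition}\label{transform}
For every $\l>0$ there exist an invertible $\cT_\l\in\cL(H)$ and $\kappa_\l\in H$ such that
$$
\|\cT_\l\|+\|\cT_\l^{-1}\|\le Ce^{L\l^{1/3}},\qquad|\kappa_\l|\le C\l e^{L\l^{1/3}},
$$
with $C$ independent of $\l$, and such that the following holds. If $u$ is bounded and $v$ is an $H$-valued solution of $\dot v=Av+uB$, then $w=\cT_\l v$ solves
\begin{equation}\label{target}
\dot w=(A-\l)w+\big(u-(\kappa_\l,v)\big)B .
\end{equation}
\end{proposition}

\pf{Proposition \ref{transform}} We proceed in four steps.

\step{Step 1: exponential solutions}
For $s\in\C$, let $g(\cdot,s)$ solve $g'''+g'+sg=0$ with $g(0)=g'(0)=0$ and $g''(0)=1$. The function $g$ and its $x$-derivatives are entire in $s$, of order at most $1/3$. Differentiating three times, one sees that $g_x^2-gg_{xx}$ solves the same Cauchy problem with $-s$ in place of $s$. It is therefore equal to $g(\cdot,-s)$.

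The eigenvalues of $A$ are the zeros of $s\mapsto g(L,-s)$, the eigenfunctions being $g(L-\cdot,-s)$. Let $Q$ be the monic polynomial whose zeros are the imaginary zeros of this function, with their multiplicities. It is real, and $Q(-s)=\pm Q(s)$. Set
$$
d(s)=\frac{g(L,-s)}{Q(s)},\qquad
e_s(x)=\frac{g(x,s)g_x(L,s)-g_x(x,s)g(L,s)}{Q(s)} .
$$
Then $d$ is a real entire function, all its zeros lie in $\Re s<0$, and
\begin{equation}\label{es}
e_s'''+e_s'+se_s=0,\quad e_s(0)=e_s(L)=0,\quad e_s'(L)=d(s),\quad e_s'(0)=\mp d(-s).
\end{equation}
Integrations by parts give
\begin{gather}
(e_s,A^*\psi)=s(e_s,\psi)-d(s)\psi'(L),\qquad\psi\in D(A^*),\label{weak}\\
(s+r)(e_s,e_r)=d(s)d(r)-d(-s)d(-r).\label{gram}
\end{gather}
By \eqref{weak}, for $\Re s>0$ we have $e_s=d(s)E_s$, where
$$
E_s=\int_0^\infty e^{-st}S(t)B\,dt .
$$
The function $E_s$ is $H$-valued and holomorphic near $\{\Re s\ge0\}$. Thus the singularities of $e_s$ are removable, and $e_s$ is an entire $H$-valued function. Uniqueness in \eqref{es} for generic $s$ gives
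\begin{equation}\label{refl}
e_s(L-x)=\pm e_{-s}(x).
\end{equation}

The $e_s$ span a dense subspace of $H$. Indeed, let $f\in H$ be real and orthogonal to all of them, and let $\psi(t)=S(t)^*f$. The Laplace transform of $\psi_x(t,L)$ is $(E_s,f)=0$, so that $\frac{d}{dt}|\psi|^2=-\psi_x(t,L)^2=0$. Exponential stability gives $f=0$.

\step{Step 2: growth of $d$}
Since $d$ has order less than $1$, Hadamard's theorem gives $d(s)=d(0)\prod(1-s/s_k)$, with $\Re s_k<0$. Hence, for $\xi\in\R$ and $0\le\sigma\le\sigma'$,
\begin{equation}\label{mono}
|d(-\sigma+i\xi)|\le|d(\sigma+i\xi)|\le|d(\sigma'+i\xi)|,
\end{equation}
and the first inequality is strict for $\sigma>0$.

For $|s|$ large, $g(L,-s)=\sum_je^{r_jL}/(3r_j^2+1)$, where the $r_j$ are the roots of $r^3+r=s$. If $\Re s\ge0$, one root is $s^{1/3}+O(|s|^{-1/3})$, and the two others have real part at most $1$. With $\gamma=\frac23+\deg Q$, it follows that
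\begin{equation}\label{asym}
C^{-1}\le|d(s)|(1+|s|)^\gamma e^{-L\Re s^{1/3}}\le C,\qquad\Re s\ge0 .
\end{equation}
In this half-plane, $|s+\l|\ge|s|$ and $|(s+\l)^{1/3}-s^{1/3}|\le\l^{1/3}$. Therefore
\begin{equation}\label{ratio}
|d(s+\l)|\le Ce^{L\l^{1/3}}|d(s)|,\qquad\Re s\ge0 .
\end{equation}
For $|s|$ large and $\Re s\ge0$, \eqref{mono} and \eqref{asym} give $|d|\le C|d(s)|$ on the discs of radius $|s|^{2/3}$ centered at $s$ and $-s$. By Cauchy's estimate,
\begin{equation}\label{dprime}
|d'(s)|+|d'(-s)|\le C(1+|s|)^{-2/3}|d(s)|,\qquad\Re s\ge0 .
\end{equation}

\step{Step 3: a space of entire functions}
Let $\cB$ be the space of entire functions $F$ such that $F(s)/d(s)$ and $F(-s)/d(s)$ belong to the Hardy space $H^2$ of the right half-plane. We equip it with the norm
$$
\|F\|^2=\frac1{2\pi}\int_\R|F(i\xi)/d(i\xi)|^2d\xi .
$$
Since $|d(-s)|<|d(s)|$ for $\Re s>0$, a theorem of de Branges \cite[Theorem 19]{dB} states that $\cB$ is a Hilbert space with reproducing kernel
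$$
\frac{d(s)d(\bar r)-d(-s)d(-\bar r)}{s+\bar r}.
$$
Define $(\cU f)(s)=(e_s,f)$. By \eqref{gram}, $\cU$ sends $e_{\bar r}$ to the kernel at $r$ and preserves the Hermitian products of these vectors. By density, $\cU$ is unitary from the complexification of $H$ onto $\cB$.

For $\psi\in H$ and $c\in\C$, we claim that
\begin{equation}\label{domain}
s\,\cU\psi-c\,d\in\cB\iff\psi\in D(A^*)\text{ and }\psi'(L)=c,
\end{equation}
and that $\cU A^*\psi=s\,\cU\psi-c\,d$ in this case. The implication from right to left is \eqref{weak}. Conversely, $A^*$ is invertible on $H$, so there is $\tilde\psi\in D(A^*)\cap H$ with $\cU A^*\tilde\psi=s\,\cU\psi-c\,d$. Then $s\,\cU(\psi-\tilde\psi)=(c-\tilde\psi'(L))d$. Since $d(0)\ne0$, we get $c=\tilde\psi'(L)$ and $\psi=\tilde\psi$.

\step{Step 4: translations}
Let $F\in\cB$. The $H^2$ bounds for $F(s)/d(s)$ and $F(-s)/d(s)$ give, for every $\sigma\in\R$,
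$$
\frac1{2\pi}\int_\R\frac{|F(\sigma+i\xi)|^2}{|d(|\sigma|+i\xi)|^2}\,d\xi\le\|F\|^2 .
$$
If $\sigma\ge0$ and $\mu\in[-\l,\l]$, then \eqref{mono} and \eqref{ratio} give
$$
|d(|\sigma+\mu|+i\xi)|\le Ce^{L\l^{1/3}}|d(\sigma+i\xi)| .
$$
We apply these two bounds to $F$ and to $F(-\cdot)$. They show that $F\mapsto F(\cdot+\mu)$ is bounded on $\cB$, with norm at most $Ce^{L\l^{1/3}}$. By \eqref{dprime}, $d'\in\cB$. We may thus define $\cT_\l$, through its transpose, and $\kappa_\l$ by
$$
\cU\cT_\l^*f=(\cU f)(\cdot+\l),\qquad
\cU\kappa_\l=d-d(\cdot+\l)=-\int_0^\l d'(\cdot+\mu)\,d\mu .
$$
Both are real, the inverse of $\cT_\l$ corresponds to the translation by $-\l$, and the stated bounds hold.

Let $\psi\in D(A^*)\cap H$, $F=\cU\psi$ and $c=\psi'(L)$. We have
$$
sF(s+\l)-c\,d(s)=\big[(s+\l)F(s+\l)-c\,d(s+\l)\big]-\l F(s+\l)-c\,(\cU\kappa_\l)(s).
$$
By \eqref{domain}, $\cT_\l^*\psi\in D(A^*)$, $(\cT_\l^*\psi)'(L)=c$ and
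$$
A^*\cT_\l^*\psi=\cT_\l^*(A^*-\l)\psi-c\,\kappa_\l .
$$
Testing the equation of $v$ against $\cT_\l^*\psi$ gives \eqref{target}.\qed

\section{Feedback laws with increasing gains}\label{s3}

Let $n_0$ be a large integer. For $n\ge n_0$, set
$$
\l_n=n^6,\qquad\e_n=e^{-n^3},\qquad t_{n_0}=0,\qquad t_{n+1}=t_n+n^{-2},\qquad I_n=[t_n,t_{n+1}],
$$
and let $\tau=\lim t_n\le1$. We denote by $C_n$ various quantities bounded by $e^{Cn^2}$, with $C$ depending only on $L$. For any fixed $\eta>0$ we have $C_n\le\e_n^{-\eta}$ and $\e_n^{1+\eta}\le\e_{n+1}$ when $n$ is large. We take $n_0$ so large that the finitely many inequalities of this type used below hold for all $n\geq n_0$.

Let $\theta_n:I_n\to[0,1]$ be continuous, equal to $0$ at the endpoints, and equal to $1$ outside a set of measure $e^{-8n^4}$. Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
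$$
F_1(t,y)=\theta_n(t)\chi(|y|/\e_n)(\kappa_{\l_n},y)\ \text{ for }t\in I_n,\qquad F_1(\tau,y)=0 .
$$
Since $|\kappa_{\l_n}|\le C_n$,
\begin{equation}\label{F1}
|F_1(t,y)|\le\min(|y|,\e_n)^{9/10}\qquad\text{for }t\in I_n .
\end{equation}
Thus $F_1$ is continuous on $[0,\tau]\times L^2$ and vanishes for $t\in\{0,\tau\}$. On each $I_n$ it is uniformly Lipschitz in $y$.

\begin{lemma}\label{lin}
Let $v$ be an $H$-valued solution of $\dot v=Av+\theta_n(\kappa_{\l_n},v)B+f$ on $[s,t]\subset I_n$, where $f$ is continuous with values in $P_HX'$. Then
$$
\sup|v|\le C_n\big(|v(s)|+\sup|f|_{X'}\big).
$$
If $[s,t]=I_n$, then also
$$
|v(t_{n+1})|\le e^{-n^4/2}|v(t_n)|+C_n\sup|f|_{X'} .
$$
\end{lemma}

\pf{Lemma \ref{lin}} Write $v=v_1+v_2$, where $\dot v_1=Av_1+f$ and $v_1(s)=0$. Then $\sup|v_1|\le C\sup|f|_{X'}$. By Proposition \ref{transform}, $w=\cT_{\l_n}v_2$ solves
$$
\dot w=(A-\l_n)w+\big[\theta_n(\kappa_{\l_n},v_1)-(1-\theta_n)(\kappa_{\l_n},v_2)\big]B .
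$$
The integral of $|t'-\cdot|^{-3/4}$ over $\{\theta_n\ne1\}$ is at most $Ce^{-2n^4}$. Lemma \ref{smooth} therefore gives, for $t'\in[s,t]$,
$$
|v_2(t')|\le C_ne^{-\l_n(t'-s)}|v(s)|+C_n\sup|v_1|+e^{-n^4}\sup|v_2| .
$$
Both estimates follow, since $\l_n(t_{n+1}-t_n)=n^4$.\qed

The next lemma is proved by a fixed point in a weighted space, in the spirit of \cite{LTT}.

\begin{lemma}\label{manifold}
There is a smooth map $h$ from a neighborhood of $0$ in $H$ into $M$, with $h(0)=0$ and $Dh(0)=0$, such that the solution of \eqref{kdv} with $u=F_1(t,y)$ and $y(0)=v^0+h(v^0)$ satisfies $y(\tau)=0$.
\end{lemma}

\pf{Lemma \ref{manifold}} Let $\mathcal Y$ be the Banach space of $y\in C^0([0,\tau);L^2)$ such that $\|y\|=\sup_n\e_n^{-1}\sup_{I_n}|y|$ is finite. Given $v^0\in H$ and $y_1,y_2\in\mathcal Y$, define $v$ and $z$ by
\begin{gather*}
\dot v=Av+\theta_n(\kappa_{\l_n},v)B+P_HN(y_1,y_2)\ \text{ on }I_n,\qquad v(0)=v^0,\\
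z(t)=-\int_t^\tau S(t-s)P_MN(y_1,y_2)\,ds .
\end{gather*}
Let $m=|v^0|+\|y_1\|\|y_2\|$. By Lemma \ref{lin},
$$
|v(t_{n+1})|\le e^{-n^4/2}|v(t_n)|+C_n\e_n^2m .
$$
By induction, $|v(t_n)|\le(\e_n/\e_{n_0})^{3/2}m$. Using Lemma \ref{lin} once more, we get $\|v+z\|\le Cm$.

Hence $v+z=\mathcal Av^0+\mathcal Q(y_1,y_2)$, where $\mathcal A$ is bounded linear, $P_M\mathcal A=0$, and $\mathcal Q$ is bounded bilinear. By the implicit function theorem, the equation $y=\mathcal Av^0+\mathcal Q(y,y)$ has a solution $y=\mathcal Av^0+O(|v^0|^2)$ which is smooth in $v^0$ near $0$. Set $h(v^0)=P_My(0)$. If $v^0$ is small, then $|y|\le\e_n$ on $I_n$. So $y$ is the closed-loop solution, and it tends to $0$ as $t\to\tau$.\qed

We now describe what happens to the other solutions.

\begin{lemma}\label{squeeze}
Let $y$ solve \eqref{kdv} with $u=F_1(t,y)$ on an interval $[s,t]\subset[0,\tau]$, with $|y(s)|$ small. Then $\sup\rho(y)\le C|y(s)|^{1/2}$. If $[s,t]=[0,\tau]$, then
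\begin{equation}\label{cone}
\sup\rho(y)\le C\rho(y(0)),\qquad|v(\tau)|\le8|z(\tau)|^{3/4}.
\end{equation}
\end{lemma}

\pf{Lemma \ref{squeeze}} All the estimates below are understood on the interval where $y$ is given. Call a time $s'\in[t_n,t_{n+1})$ regular if $r=|y(s')|\le\e_n^{6/5}$.

If $s'$ is not regular, then $|u|\le\e_n^{9/10}\le r^{3/4}$ after $s'$, by \eqref{F1}. So \eqref{energy} gives
\begin{equation}\label{irr}
|y|\le2r^{3/4}\quad\text{on }[s',\tau].
\end{equation}
Suppose that $s'$ is regular. As long as $|y|\le\e_n$ in $I_n$, Lemma \ref{lin} and \eqref{vz} give $\sup|y|\le C_n(r+\sup|y|^2)$. By continuity,
\begin{equation}\label{reg}
|y|\le C_nr\le r^{9/10}<\e_n\quad\text{on }[s',t_{n+1}].
\end{equation}
Write $r_n=|y(t_n)|$. If $t_n$ is regular, then $C_nr_n^2\le\e_nr_n/2$, and Lemma \ref{lin} and \eqref{vz} give
\begin{equation}\label{reg2}
\begin{gathered}
|v(t_{n+1})|\le\e_nr_n,\qquad\sup_{I_n}|z|\le|z(t_n)|+\e_nr_n,\\
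\sup_{I_n}|v|\le C_n|v(t_n)|+\e_nr_n .
\end{gathered}
\end{equation}

Start from some $t_k$, and let $m\in[k,+\infty]$ be the first index for which $t_m$ is not regular, with $t_\infty=\tau$. For $k\le n<m$, \eqref{reg2} gives $r_{n+1}\le(1+2\e_n)r_n\le2r_k$. Since $C_n\e_{n-1}\le1$, it also gives $|y|\le Cr_k$ on $I_n$ for $k<n<m$. Together with \eqref{irr} and \eqref{reg}, this yields $|y|\le Cr_k^{3/4}$ on $[t_k,\tau]$.

For an arbitrary initial time $s$, we first apply \eqref{irr} or \eqref{reg}. We obtain $|y|\le C|y(s)|^{27/40}\le C|y(s)|^{2/3}$. Then \eqref{vz} gives $|z|\le C|y(s)|$, which proves the first assertion.

Now let $s=0$, which is regular because $y(0)$ is small. On $[0,t_m]$ we have $|y|\le C|y(0)|$, and hence $\rho(y)\le C\rho(y(0))$ by \eqref{vz}. If $m=+\infty$, then $y(\tau)=0$ and we are done. Otherwise,
$$
|v(t_m)|\le\e_{m-1}^{11/5}\le\e_m^2\le r_m/2,
$$
so that $|z(t_m)|\ge r_m/2$. On $[t_m,\tau]$, \eqref{irr} shows that $|z|$ varies by at most $Cr_m^{3/2}\le r_m/4$. Thus, on this interval,
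$$
r_m/4\le|z|\le4|z(t_m)|,\qquad|v|\le2r_m^{3/4}\le8|z|^{3/4}.
$$
This proves \eqref{cone}.\qed

\section{Return trajectories}\label{s4}

In this section we assume that $q\ge1$, and we prove the following result.

\begin{proposition}\label{return}
There exist $T_1>0$ and a continuous map $F_2:[0,T_1]\times L^2\to\R$ with the following properties.
\begin{itemize}
\item[\rm(i)] $|F_2(t,y)|\le C\rho(y)$, and $F_2$ vanishes for $t\in\{0,T_1\}$.
\item[\rm(ii)] For each $t_0<T_1$ and $y^0\ne0$, $F_2$ is Lipschitz in $y$ near $y^0$, uniformly for $t$ in a right neighborhood of $t_0$.
\item[\rm(iii)] If $y(0)$ is small and $|v(0)|\le8|z(0)|^{3/4}$, then the solution of \eqref{kdv} with $u=F_2(t,y)$ satisfies $P_1\big(z(T_1)-h(v(T_1))\big)=0$.
\end{itemize}
\end{proposition}

We first show that the quadratic term acts on every rotating mode. Results of this kind go back to \cite{Ce,CeC}, and the interaction of two frequencies is analyzed in \cite{CKN}. We give a direct argument, valid for all lengths.

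\begin{lemma}\label{freq}
There exist $N_1,\dots,N_q\in\Z^+$ such that, with $\xi_j=N_jp_j$ and $\eta_j=-(N_j+1)p_j$, the following holds.
\begin{itemize}
\item[\rm(a)] $K_j:=\int_0^LE_{i\xi_j}E_{i\eta_j}\f_j'\,dx\ne0$ for every $j$.
\item[\rm(b)] If $\omega,\omega'\in\{0,\pm\xi_k,\pm\eta_k;\ 1\le k\le q\}$ and $\omega+\omega'=-p_j$, then $\{\omega,\omega'\}=\{\xi_j,\eta_j\}$.
\end{itemize}
\end{lemma}

\pf{Lemma \ref{freq}} Fix $j$, and write $\f=\f_j$, $\mu=ip_j$, $r=-\mu-s$ and
$$
J(s)=\int_0^Le_se_r\f'\,dx .
$$
It suffices to prove that $J\not\equiv0$. Indeed, $J$ is entire of order less than $1$, so it then has $J(iNp_j)\ne0$ for infinitely many $N\in\Z^+$. Choosing $N_1,\dots,N_q$ successively large among these values gives (a) and (b).

For $sr\ne0$, let $f=-(e_s''+e_s)/s$ and $\tilde f=-(e_r''+e_r)/r$. They solve the same differential equations as $e_s$ and $e_r$, and $f'=e_s$, $\tilde f'=e_r$. Therefore
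$$
(f\tilde f)'''+(f\tilde f)'=\mu f\tilde f+3(e_se_r)' .
$$
Multiplying by $\f$, integrating by parts and using \eqref{phi}, we obtain
\begin{equation}\label{J}
-3sr\,J(s)=\big[\f''e_s''e_r''\big]_{x=0}^{x=L}.
\end{equation}

The entire functions $e_s''(L)$ and $e_s''(0)$ are linearly independent. Indeed, suppose that $c_1e_s''(L)-c_0e_s''(0)\equiv0$. Let $w$ be a polynomial with $w(0)=c_0$, $w(L)=c_1$ and $w'(0)=w'(L)=0$. Multiplying \eqref{es} by $w$ gives $s(e_s,w)=(e_s,w'+w''')$. By \eqref{domain}, $P_Hw\in D(A^*)$. Since $M\subset D(A^*)$, we get $w\in D(A^*)$, and so $c_0=c_1=0$.

Let $b(s)=e_s''(L)$. By \eqref{refl}, $e_s''(0)=\pm b(-s)$. Thus $b(s)/b(-s)$ is not constant. Since $b$ has order less than $1$, this quotient has a zero or a pole. If $J\equiv0$, then \eqref{J} gives
$$
\f''(L)\frac{b(s)}{b(-s)}=\f''(0)\frac{b(s+\mu)}{b(-s-\mu)} .
$$
The zeros and poles of the quotient are then $\mu$-periodic, so $b$ vanishes on an arithmetic progression. This is impossible for a nonzero function of order less than $1$.\qed

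Consider a control of the form
\begin{equation}\label{U}
U(t)=\gamma_0+2\Re\sum_j\big(\gamma_je^{i\xi_jt}+\gamma_j'e^{i\eta_jt}\big),\qquad\gamma_0\in\R .
\end{equation}
The solution of $\dot V=AV+UB$ with $V(0)\in H$ is $V(t)=\Pi(t)+S(t)(V(0)-\Pi(0))$, where
$$
\Pi(t)=\gamma_0E_0+2\Re\sum_j\big(\gamma_je^{i\xi_jt}E_{i\xi_j}+\gamma_j'e^{i\eta_jt}E_{i\eta_j}\big).
$$
By Lemma \ref{freq}(b) and the exponential stability on $H$, for every $T'>0$,
\begin{equation}\label{mean}
\frac12\int_0^{T'}e^{ip_jt}\int_0^LV^2\f_j'\,dx\,dt=T'K_j\gamma_j\gamma_j'+R_j,
\end{equation}
where $R_j$ is a quadratic form in $(\gamma_0,\gamma,\gamma',V(0))$ whose norm is bounded independently of $T'$.

Let $h_2(v)=\frac12D^2h(0)(v,v)$. For $U\in C^0([0,T_1])$, let $(V,Z)$ solve
\begin{equation}\label{quad}
\dot V=AV+UB,\qquad\dot Z=AZ+P_MN(V),\qquad V(0)=0,\quad Z(0)=0,
\end{equation}
and set $\cP(U)=P_1\big(Z(T_1)-h_2(V(T_1))\big)$.

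\begin{lemma}\label{loop}
There exist $T_1>0$ and $\bar U\in C^\infty([0,T_1])$, vanishing at $0$ and $T_1$, such that $\cP(\bar U)=0$, $D\cP(\bar U)$ is onto $M_1$, and the solution $(\bar V,\bar Z)$ of \eqref{quad} satisfies $\bar V(t)\ne0$ for $0<t\le T_1$.
\end{lemma}

\pf{Lemma \ref{loop}} For smooth $U$ and $t>0$,
$$
V(t)=U(t)E_0-U(0)S(t)E_0-\int_0^tS(t-s)E_0\,\dot U(s)\,ds .
$$
The last two terms belong to $D(A)$, so $V_x(t,L)=U(t)$. In particular, $V(t)\ne0$ whenever $U(t)\ne0$.

Let $U_\gamma$ be given by \eqref{U} with $\gamma_0=4q+1$, $\gamma_j'=1$ and $|\gamma_j|\le1$. Then $U_\gamma\ge1$. By \eqref{mean},
$$
\big(S(-T_1)\cP(U_\gamma)\big)_j=T_1K_j\gamma_j+\tilde R_j(\gamma),
$$
where $\tilde R_j$ is a polynomial of degree at most $2$ in $(\gamma,\bar\gamma)$, with coefficients bounded independently of $T_1$. Fix $T_1$ large. By the contraction principle, $\gamma\mapsto\cP(U_\gamma)$ has a zero in the open unit polydisc, at which its differential is invertible. The corresponding $V(T_1)$ is not $0$.

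Now let $\theta$ be smooth, with $0<\theta\le1$ on $(0,T_1)$, $\theta(0)=\theta(T_1)=0$, and $\theta=1$ outside a small set. As the measure of this set tends to $0$, Lemma \ref{smooth} shows that the coefficients of the polynomial $\cP(\theta U_\gamma)$ converge to those of $\cP(U_\gamma)$, and that the final states converge too. The nondegenerate zero persists, and $V(T_1)$ remains nonzero. We take $\bar U=\theta U_\gamma$ at this zero.\qed

\pf{Proposition \ref{return}} For $Y=V+Z\in H\oplus M$ and $a>0$, let $D_aY=aV+a^2Z$. Then $\rho(D_aY)=a\rho(Y)$. With $y=D_aY$ and $u=aU$, system \eqref{vz} becomes
\begin{equation}\label{scaled}
\dot Y=AY+UB+N_a(Y),\qquad N_a(Y)=(aP_H+P_M)N(V+aZ).
\end{equation}
The final condition in (iii) becomes $\Gamma_a(Y(T_1))=0$, where
$$
\Gamma_a(Y)=P_1\big(Z-a^{-2}h(aV)\big).
$$
Both $N_a$ and $\Gamma_a$ extend smoothly to $a=0$. For $a=0$ we recover \eqref{quad} and the map $\cP$. Set
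$$
\bar Y=\bar V+\bar Z,\qquad k(t)=\bar U(t)\bar V(t)/|\bar V(t)|^2\quad(0<t\le T_1),
$$
so that $(k,\bar V)=\bar U$. The rest of the proof has four steps.

\step{Step 1: a finite family of corrections}
By Lemma \ref{smooth}, $D\cP(\bar U)$ is continuous for the norm of $L^5(0,T_1)$. So we can fix $s_0\in(0,T_1)$ such that it is onto when restricted to controls supported in $(s_0,T_1)$. On $[s_0,T_1]$, let $\bar\cE$ be the evolution operator associated with
$$
\bar\Lambda(t)=(k(t),\cdot)B+DN_0(\bar Y(t)),
$$
and let
$$
\bar\ell(s)=D\Gamma_0(\bar Y(T_1))\,\bar\cE(T_1,s)B\in M_1 .
$$
This function is continuous on $[s_0,T_1)$. Let $U_1$ be supported in $(s_0,T_1)$, and let $V_1$ solve $\dot V_1=AV_1+U_1B$, $V_1(0)=0$. Then
$$
D\cP(\bar U)U_1=\int_{s_0}^{T_1}\bar\ell\,\big(U_1-(k,V_1)\big)ds .
$$
Hence the values of $\bar\ell$ span $M_1$.

Choose $s_1<\dots<s_{2q}$ in $(s_0,T_1)$ such that the vectors $\ell_i=\bar\ell(s_i)$ form a basis of $M_1$. Let $|\cdot|_1$ be the sum of the moduli of the coordinates in this basis. Choose disjoint compact intervals $J_i\subset(s_0,T_1)$ around the $s_i$ such that
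\begin{equation}\label{near}
|\bar\ell(s)-\ell_i|_1\le1/4\qquad\text{for }s\in J_i .
\end{equation}
Let $\beta_i$ be continuous, positive in the interior of $J_i$, zero elsewhere, and of integral $1$. Put $m_i(t)=\int_t^{T_1}\beta_i$.

For small $\delta>0$, we call $\delta$-trajectory a triple $(a,c,Y)$, with $0<a\le\delta$ and $c\in[-\delta,\delta]^{2q}$, such that $Y$ solves \eqref{scaled} on $[s_0,T_1]$ with
$$
U=(k,V)+\sum_ic_i\beta_i,\qquad\sup|Y-\bar Y|\le\delta,\qquad\Gamma_a(Y(T_1))=0 .
$$
For this choice of $U$, the map $(a,Y(s_0),c)\mapsto\Gamma_a(Y(T_1))$ is smooth near $(0,\bar Y(s_0),0)$ and vanishes at this point. Its partial derivatives with respect to the $c_i$ at this point are the vectors $\int\beta_i\bar\ell$, which form a basis by \eqref{near}. The implicit function theorem gives the following fact.

\smallskip
(A) {\it For every small $\delta$ there is $\delta_1>0$ such that, if $0<a\le\delta_1$ and $|Y^0-\bar Y(s_0)|\le2\delta_1$, then there is a $\delta$-trajectory $(a,c,Y)$ with $Y(s_0)=Y^0$.}

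\step{Step 2: the current state determines the correction}
We claim the following.

\smallskip
(B) {\it There are $\delta_0>0$ and $C_*\ge1$ such that any two $\delta_0$-trajectories $(a,c,Y)$ and $(a,\tilde c,\tilde Y)$ with the same $a$ satisfy}
$$
m_i(t)|c_i-\tilde c_i|\le C_*|Y(t)-\tilde Y(t)|,\qquad t\in[s_0,T_1],\quad1\le i\le2q .
$$

Since $N_a$ is quadratic, $Y-\tilde Y$ solves the linear equation of Lemma \ref{smooth}(ii) with
$$
\Lambda=(k,\cdot)B+DN_a\big((Y+\tilde Y)/2\big),\qquad f=\sum_i(c_i-\tilde c_i)\beta_iB .
$$
Moreover $\Gamma'\big(Y(T_1)-\tilde Y(T_1)\big)=0$, where $\Gamma'$ is the mean of $D\Gamma_a$ on the segment between the two final states. As $\delta_0\to0$, $\Lambda$ and $\Gamma'$ converge uniformly to $\bar\Lambda$ and $D\Gamma_0(\bar Y(T_1))$. So, for $\delta_0$ small, $\ell(s)=\Gamma'\cE(T_1,s)B$ satisfies $|\ell-\ell_i|_1\le1/2$ on $J_i$. Duhamel's formula between $t$ and $T_1$ gives
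$$
\sum_i(c_i-\tilde c_i)\int_t^{T_1}\beta_i\ell\,ds=-\Gamma'\cE(T_1,t)\big(Y(t)-\tilde Y(t)\big).
$$
The norm $|\cdot|_1$ of the left side is at least $\frac12\sum_im_i(t)|c_i-\tilde c_i|$. That of the right side is at most $C|Y(t)-\tilde Y(t)|$. This proves (B).

\step{Step 3: the correction as a feedback law}
We use a variant of McShane's extension formula \cite{McS}. Fix $\delta$ small compared with $\delta_0$ and with $\min_{[s_0,T_1]}|\bar V|$. Let $J_i'$ be $J_i$ without its right endpoint. For $t\in J_i'$, set
$$
\Phi_i^\pm(t,y)=\sup_{(a,c,Y)}\ a\Big(\pm c_i-\frac{C_*}{m_i(t)}\big|D_a^{-1}y-Y(t)\big|\Big)_+,
$$
where the supremum is over all $\delta$-trajectories. Define $f(t,y)=\beta_i(t)(\Phi_i^+-\Phi_i^-)(t,y)$ for $t\in J_i'$, and $f(t,y)=0$ for the other $t\in[0,T_1]$.

A term of the supremum can be nonzero only if $|D_a^{-1}y-Y(t)|\le\delta$. In that case $|D_a^{-1}y-\bar Y(t)|\le2\delta$, and so
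\begin{equation}\label{scale}
|v|/a=|\bar V(t)|+O(\delta),\qquad C^{-1}\rho(y)\le a\le C\rho(y).
\end{equation}
Hence $0\le\Phi_i^\pm\le C\rho(y)$. Each term is Lipschitz in $y$ with constant $C_*/(a\,m_i(t))$. By \eqref{scale}, $\Phi_i^\pm$ is locally Lipschitz in $y\ne0$, locally uniformly for $t\in J_i'$. The functions $Y$ are equicontinuous on $J_i$, by Duhamel's formula and Lemma \ref{smooth}(i). So $\Phi_i^\pm$ is continuous on $J_i'\times L^2$. Since $\beta_i$ vanishes at the endpoints of $J_i$, the map $f$ is continuous.

We claim that, for every $\delta$-trajectory $(\tilde a,\tilde c,\tilde Y)$,
\begin{equation}\label{tent}
f\big(t,D_{\tilde a}\tilde Y(t)\big)=\tilde a\sum_i\tilde c_i\beta_i(t).
\end{equation}
Let $t\in J_i'$ and $y=D_{\tilde a}\tilde Y(t)$. The term associated with $(\tilde a,\tilde c,\tilde Y)$ gives $\Phi_i^\pm(t,y)\ge(\pm\tilde a\tilde c_i)_+$. Now let $(a,c,Y)$ give a nonzero term. The first relation in \eqref{scale} holds for both $a$ and $\tilde a$, so $\tilde a/a=1+O(\delta)$. Therefore
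$$
\big(a,\ (\tilde a/a)\tilde c,\ D_{\tilde a/a}\tilde Y\big)
$$
is a $\delta_0$-trajectory: it is the same solution of \eqref{kdv}, written at the scale $a$. By (B),
$$
|ac_i-\tilde a\tilde c_i|\le a\,\frac{C_*}{m_i(t)}\big|Y(t)-D_a^{-1}y\big| .
$$
So this term is at most $(\pm\tilde a\tilde c_i)_+$. Hence $\Phi_i^\pm(t,y)=(\pm\tilde a\tilde c_i)_+$, which proves \eqref{tent}.

\step{Step 4: launching the trajectory}
Let $\delta_1$ be given by (A). Choose $s_*\in(0,s_0)$ such that $|\bar Z|\le\delta_1/2$ on $[0,s_*]$. For $t\le s_*$, define $\alpha=\alpha(t,y)\ge0$ by
\begin{equation}\label{alpha}
\big(\delta_1+|\bar V(t)|^2\big)\alpha^2=|v|^2+\big|z-\alpha^2\bar Z(t)\big| .
\end{equation}
This is a fixed point equation for $\alpha^2$, with contraction constant at most $1/2$. Its unique solution is continuous in $t$, Lipschitz in $(|v|^2,z)$, and comparable to $\rho(y)^2$. Thus $\alpha$ is locally Lipschitz in $y\ne0$, and $\alpha(t,D_aY)=a\alpha(t,Y)$.

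Let $\chi_1$ be continuous, equal to $0$ near $0$ and to $1$ on $[s_*,T_1]$. We set
$$
F_2(t,y)=(1-\chi_1(t))\,\alpha(t,y)\bar U(t)+\chi_1(t)(k(t),v)+f(t,y).
$$
Properties (i) and (ii) hold. By (i), \eqref{energy} and \eqref{vz}, Gronwall's lemma applies to $|y|^2+|z|$. Hence every closed-loop solution with $y(s)$ small satisfies
\begin{equation}\label{F2}
\rho(y(t))\le C\rho(y(s)),\qquad0\le s\le t\le T_1 .
\end{equation}
In particular, a solution which vanishes at some time remains zero. At the other times, (ii) and Lemma \ref{smooth} give local existence and uniqueness to the right. By \eqref{F2} the control stays bounded, so a solution has a limit at the end of its interval of existence. Thus the closed-loop solution exists up to $T_1$ and is unique.

It remains to prove (iii). We may assume that $z(0)\ne0$. Let $a=(|z(0)|/\delta_1)^{1/2}$ and $Y=D_a^{-1}y$. Then $|Z(0)|=\delta_1$ and $|V(0)|\le Ca^{1/2}$. On $[0,s_0]$ we have $F_2(t,D_aY)=aF_2(t,Y)$, so $Y$ solves \eqref{scaled} with $U=F_2(t,Y)$.

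Consider $Y^*(t)=\bar Y(t)+S(t)Z(0)$. By \eqref{alpha}, $\alpha(t,Y^*(t))=1$ on $[0,s_*]$. Hence $F_2(t,Y^*(t))=\bar U(t)$ on $[0,s_0]$, and $Y^*$ solves the same closed-loop system with $a=0$. Its $M$-component has norm at least $\delta_1/2$ on $[0,s_*]$, and its $H$-component is $\bar V\ne0$ on $[s_*,s_0]$. So $F_2$ is Lipschitz in a fixed neighborhood of $Y^*$, uniformly with respect to $Z(0)$. Gronwall's lemma with kernel $t^{-3/4}$ gives $|Y-Y^*|\le Ca^{1/2}$ on $[0,s_0]$.

If $y(0)$ is small, we conclude that $a\le\delta_1$ and $|Y(s_0)-\bar Y(s_0)|\le2\delta_1$. By (A), some $\delta$-trajectory with this value of $a$ starts from $Y(s_0)$. By \eqref{tent}, its image under $D_a$ solves the closed-loop system on $[s_0,T_1]$. By uniqueness, this image is $y$. Hence $\Gamma_a(Y(T_1))=0$, which is (iii).\qed

\section{Proof of Theorem \ref{th1}}\label{s5}

\pf{Theorem \ref{th1}} Suppose first that $q\ge1$. Let $T=2\tau+T_1$, and let $F$ be the $T$-periodic map defined by
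$$
F(t,y)=\left\{\begin{array}{ll}
F_1(t,y)&\text{for }0\le t\le\tau,\\[2pt]
F_2(t-\tau,y)&\text{for }\tau\le t\le\tau+T_1,\\[2pt]
F_1(t-\tau-T_1,y)&\text{for }\tau+T_1\le t\le T .
\end{array}\right.
$$
It is continuous, because each piece vanishes at the ends of its interval. The bound on $F$ follows from \eqref{F1} and Proposition \ref{return}(i).

Let $y(s)=y^0$ be small. By Lemma \ref{squeeze} and \eqref{F2}, any solution satisfies $\rho(y)\le C|y^0|^{1/2}$ until the end of the stage containing $s$. Each further stage multiplies this bound by a constant. Thus $\rho(y)\le C|y^0|^{1/2}$ on $[s,s+2T]$. Existence and uniqueness on this interval follow as in Step 4 above, and a solution which reaches $0$ stays there.

Now let $y^0\in\cW$, so that the solution remains in $\cW$. The interval $[s,s+2T]$ contains a full period, which we may take to be $[0,T]$. By \eqref{cone}, $|v(\tau)|\le8|z(\tau)|^{3/4}$. By Proposition \ref{return}(iii), the state $y^1=y(\tau+T_1)$ and the state
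$$
\tilde y^1=P_Hy^1+h(P_Hy^1)
$$
have the same components in $H\oplus M_1$. By Lemma \ref{manifold}, the last stage steers $\tilde y^1$ to $0$. Since the complement of $\cW$ is invariant, $\tilde y^1\in\cW$. Then \eqref{graph} gives $y^1=\tilde y^1$. Therefore $y(T)=0$, and \eqref{main} follows.

If $q=0$, we take $T=\tau$ and extend $F_1$ periodically. The bounds are the same. At the end of a full period, \eqref{cone} and \eqref{graph} give $|y|\le C|z|^{3/4}\le C|y|^{3/2}$. Since $y$ is small, $y=0$.\qed

\begin{remark}\label{rem}{\rm
If $q=0$, and in particular if $L\notin\cN$, the period $T=\tau$ can be made arbitrarily small by increasing $n_0$. If $L\in\cN\setminus2\pi\Z^+$ and a solution goes from $y^0\in M$ to $0$ in time $2T$, then \eqref{vz} gives $|y^0|\le CT\sup|y|^2$. So the exponent $1/2$ in \eqref{main} cannot be increased, whatever the control.}
\end{remark}

\pf{Proposition \ref{neg}} There is $C>0$ such that, for $|y|\le1$, both $|\nu(y)|$ and $|\int_0^Ly(\psi_y^2)_x\,dx|$ are at most $C|y|$. Let $c=1/(2C)$, and suppose that $|y(t)|\le c/t\le1$ for all $t\ge t_0$. By \eqref{lax}, $\nu(y(t_0))\ne0$ and
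$$
|\nu(y(t_0))|\,(t_0/t)^{1/2}\le|\nu(y(t))|\le1/(2t),\qquad t\ge t_0 .
$$
This is impossible for $t$ large.\qed

\section{Proof of Theorem \ref{th2}}\label{s6}

The rotation of the uncontrollable modes will provide the oscillations of \eqref{U}. In this section, $z$ stands for $P_1y\in\C^q$, while $\rho$ keeps its meaning.

\medskip
\pf{Theorem \ref{th2}} With the notation of Lemma \ref{freq}, and for a small $\e>0$, set
$$
\sigma(\zeta)=2\Re\sum_{j=1}^q\big(\bar\zeta_j^{\,N_j}-K_j^{-1}\zeta_j^{N_j+1}\big),\qquad
G(y)=\e\,\frac{|z|}{\rho(y)}\,\sigma\Big(\frac z{|z|}\Big),
$$
with $G(y)=0$ if $z=0$. The map $G$ is locally Lipschitz outside $0$, and $|G(y)|\le C\e|z|^{1/2}$.

Let $T_0\ge1$, to be chosen later. Below, $c$ and $C$ depend only on $L$, while $C'$ may also depend on $T_0$. Let $y^0\in\cW$ with $|y^0|\le\e^4$, and put
$$
R^2=|v^0|^2+\e^2|z^0| .
$$
Then $R\le\e$ and $|z^0|\le\e R$, and so $|y^0|\le CR$ by \eqref{graph}. On $[0,T_0]$, \eqref{energy} and \eqref{vz} give
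$$
\sup|y|^2\le CR^2+C'\e^2\big(|z^0|+\sup|y|^2\big).
$$
For $\e$ small, we deduce that
\begin{equation}\label{apriori}
|y(t)|\le C'R,\qquad|z(t)-S(t)z^0|\le C'R^2 .
\end{equation}
Existence and uniqueness on $[0,T_0]$ follow as in Section \ref{s4}.

Let $\zeta=z^0/|z^0|$ and $U(t)=\e|z^0|^{1/2}\sigma(S(t)\zeta)$, with $\zeta=0$ if $z^0=0$. This control has the form \eqref{U}, with $\gamma_0=0$, $|\gamma_j|+|\gamma_j'|\le C\e|z^0|^{1/2}$ and
$$
K_j\gamma_j\gamma_j'=-\e^2|\zeta_j|^{2N_j}z_j^0 .
$$
Let $V$ solve $\dot V=AV+UB$, $V(0)=v^0$. The map $z\mapsto|z|^{1/2}\sigma(z/|z|)$ is H\"older continuous of exponent $1/2$. Moreover, \eqref{graph} gives
$$
0\le|z|^{1/2}-|z|/\rho(y)\le\rho(y)-|z|^{1/2}\le C|y| .
$$
By \eqref{apriori}, it follows that $|G(y(t))-U(t)|\le C'\e R$. Then \eqref{vz}, \eqref{graph} and \eqref{apriori} give $|y-V|\le C'\e R$ on $[0,T_0]$. Using \eqref{mean}, we obtain
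$$
\Big|e^{ip_jT_0}z_j(T_0)-\big(1-\e^2T_0|\zeta_j|^{2N_j}\big)z_j^0\Big|\le(C+C'\e)R^2 .
$$
On the unit sphere, $\sum_j|\zeta_j|^{2N_j+2}$ has a positive lower bound. Hence, if $\e^2T_0\le1$,
\begin{align*}
|z(T_0)|&\le(1-c\e^2T_0)|z^0|+(C+C'\e)R^2,\\
|v(T_0)|^2&\le Ce^{-cT_0}|v^0|^2+C\e^2|z^0|+C'\e^2R^2 .
\end{align*}
Fix the constant $C$ of these two inequalities, and let $W(y)=|z|+4C|v|^2$. Choose $T_0$ such that $Ce^{-cT_0}\le1/8$ and $cT_0\ge4C^2+C+2$. Then choose $\e$ small. We get
$$
W(y(T_0))\le(1-\e^2)W(y^0).
$$
Near $0$ in $\cW$, $W$ is comparable to $\rho^2$. So, if $y^0$ is small enough, this estimate can be iterated. Together with \eqref{apriori}, it gives $|y(t)|\le C'e^{-\mu t}|y^0|^{1/2}$ for some $\mu>0$. The argument includes the case $q=0$, in which $z=0$ and $G=0$.\qed

\appendix
\section{Appendix}

\pf{Lemma \ref{smooth}} The smoothing property is essentially known (see \cite{CCS,MRRR}). Let $\tilde A=A-1$, $y^0\in D(A^2)$ and $y(t)=e^{-t}S(t)y^0$. For $f\in D(A^2)$ we have $|f|_{H^4}\le C|\tilde Af|_{H^1}$. By interpolation,
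$$
|\tilde Af|\le C|f|_{H^1}^{1/3}|\tilde Af|_{H^1}^{2/3}.
$$
The function $|\tilde Ay(t)|$ is nonincreasing. Applying H\"older's inequality, and \eqref{kato} to both $y$ and $\tilde Ay$, we get, for $0<t\le1/2$,
$$
t|\tilde Ay(2t)|^2\le\int_t^{2t}|\tilde Ay|^2\le C|y^0|^{2/3}|\tilde Ay(t)|^{4/3}.
$$
Thus the finite quantity $m=\sup_{0<t\le1}t^{3/2}|\tilde Ay(t)|$ satisfies $m^2\le C|y^0|^{2/3}m^{4/3}$, that is, $m\le C|y^0|$. By density, $S(t)$ maps $L^2$ into $D(A)$ with norm at most $Ct^{-3/2}$ for $t\le1$. In particular, it is norm continuous for $t>0$.

The same holds for $S(t)^*$, by reflection. The inequality $|f'|_{L^\infty}\le C|f|^{1/2}|f|_{H^3}^{1/2}$ then gives $\|S(t)^*\|_{\cL(L^2,X)}\le Ct^{-3/4}$ for $t\le1$. Part (i) follows by duality and the semigroup property.

For (ii), we solve
$$
\cE(t,s)=S(t-s)+\int_s^tS(t-r)\Lambda(r)\cE(r,s)\,dr
$$
by iteration. The $n$-th convolution power of $t^{-3/4}$ is $\Gamma(1/4)^nt^{n/4-1}/\Gamma(n/4)$. So the series converges in both norms of the statement, uniformly for bounded $\Lambda$. Each term has the required continuity properties, by (i) and dominated convergence. The same iteration gives uniqueness and the formula for $Y$.\qed

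\pf{\eqref{lax}} This computation is that of \cite{ZL}. The eigenvalue is simple. Hence $\nu$ is smooth on $L^2$, with gradient $-f/6$, where $f=\psi_y^2$, and $y\mapsto f$ is continuous from $L^2$ into $H^2_0$. An energy solution satisfies $y_t\in L^2_tH^{-2}$. Mollifying in time, we get $\frac d{dt}\nu(y)=-\frac16\langle y_t,f\rangle$.

For almost every $t$, $y(t)\in H^1_0$. Then $f\in H^3$ and
$$
f'''=-\big(4\nu+1+\tfrac23y\big)f'-\tfrac13y_xf .
$$
Consequently,
$$
\langle y_t,f\rangle=\int_0^Ly(f'+f''')\,dx+\frac12\int_0^Ly^2f'\,dx=-4\nu\int_0^Lyf'\,dx,
$$
which gives \eqref{lax}.\qed

\end{document}
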